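\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title{Optimal $H^\infty$ functional calculus for quantum Markov semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the generator of every KMS-detailed-balance quantum Markov semigroup (QMS) on a $\sigma$-finite von Neumann algebra has a bounded $H^\infty$ functional calculus on $L^p$, $1<p<\infty$. The optimal angle for this class is $\frac\pi2|1-\frac2p|$. For trace-symmetric and GNS-detailed-balance QMSs the optimal angle is $\arcsin|1-\frac2p|$, which is the noncommutative form of a theorem of Carbonaro and Dragi\v cevi\'c. Trace-preserving QMSs without any symmetry have a calculus of angle $\frac\pi2$. The proofs use a noncommutative Bellman function in place of a Markov dilation. As an application of the method, we extend the $p$-Poincar\'e inequality of Junge and Wang to KMS detailed balance on matrix algebras, with a dimension-free constant $O(p)$.
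\end{abstract}

\tableofcontents

\section{Introduction}

A basic problem about a Markov semigroup $e^{-tL}$ is to decide which consequences of the spectral theorem on $L^2$ survive on $L^p$. Junge and Wang \cite{JW} proved one such transfer for QMSs with GNS detailed balance: a spectral gap implies an $L^p$ Poincar\'e inequality. The general problem asks for which functions $m$ the operator $m(L)$ is bounded on $L^p$. In the commutative case, Stein \cite{Stein} and Cowling \cite{Cow} showed that it suffices for $m$ to be bounded and holomorphic on a sector, and Carbonaro and Dragi\v cevi\'c \cite{CD} found the optimal sector.

The noncommutative problem goes back to Junge, Le Merdy and Xu \cite{JLX}, who based noncommutative Littlewood--Paley theory on this functional calculus. The known general results rely on Markov dilations, as does \cite{JW}. Dilations do not give the optimal sector. They also need not exist for semigroups without symmetry \cite{HM}, or for semigroups that satisfy only KMS detailed balance, such as the quantum Gibbs samplers of \cite{CKG}. In this paper we determine the optimal sector in each of these settings.

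Let $\M$ be a von Neumann algebra with a faithful normal state $\phi$, whose density in Haagerup's $L^1(\M)$ is $h$. Let $L^p(\M,\phi)$ be Kosaki's symmetric space \cite{Kos}, with norm and bilinear pairing
\[
\|x\|_{p,\phi}=\|h^{1/2p}xh^{1/2p}\|_{L^p(\M)},\qquad (x,y)=\tr(h^{1/2}xh^{1/2}y).
\]
A QMS $T_t=e^{-tL}$ is a weak$^*$-continuous semigroup of normal unital completely positive maps. If it preserves $\phi$, it is contractive on every $L^p(\M,\phi)$. It satisfies \emph{KMS detailed balance} if $(T_tx,y)=(x,T_ty)$. It satisfies \emph{GNS detailed balance} if it also commutes with the modular group $\sigma_t$ of $\phi$. For a trace, both conditions reduce to trace symmetry.

Put $\Sigma_\gamma=\{z\ne0:|\arg z|<\gamma\}$. Let $H_0^\infty(\Sigma_\gamma)$ be the space of bounded holomorphic functions on $\Sigma_\gamma$ that decay polynomially at $0$ and $\infty$. For such $m$, the operator $m(L)$ is defined on $L^2(\M,\phi)$ by the spectral theorem if $L$ is self-adjoint, and by the Cauchy integral if $\gamma>\pi/2$.

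\begin{definition}
The QMS has an \emph{$H^\infty$ calculus of angle $\gamma_0$ on $L^p$} if for every $\gamma\in(\gamma_0,\pi)$ there is a constant $C$ such that
\begin{equation}\label{eq:calc}
\|m(L)x\|_{p,\phi}\le C\sup_{\Sigma_\gamma}|m|\;\|x\|_{p,\phi},
\qquad m\in H^\infty_0(\Sigma_\gamma),\ x\in\M .
\end{equation}
\end{definition}

\begin{theorem}\label{main}
Let $(T_t)$ be a $\phi$-preserving QMS on $(\M,\phi)$ and let $1<p<\infty$. Then $(T_t)$ has an $H^\infty$ calculus on $L^p$ of angle
\begin{enumerate}
\item[(i)] $\arcsin|1-\frac2p|$, if it satisfies GNS detailed balance;
\item[(ii)] $\frac\pi2|1-\frac2p|$, if it satisfies KMS detailed balance;
\item[(iii)] $\frac\pi2$, if it commutes with the modular group, and in particular whenever $\phi$ is a trace.
\end{enumerate}
The constant in \eqref{eq:calc} depends only on $p$ and $\gamma$. Each angle is optimal for its class.
\end{theorem}

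The three classes are stable under matrix amplification, so the calculus is completely bounded. For $p\neq2$ the first angle is strictly smaller than the second. Thus the $L^p$ theory distinguishes the two notions of detailed balance.

Following \cite{CD}, we estimate $\int_0^\infty|\tau(La_t\cdot b_t)|\,dt$ for orbits $a_t\in L^p$ and $b_t\in L^q$ by finding a functional that decreases along the flow. The functional of Nazarov and Treil \cite{NT} used in \cite{CD} is defined by a pointwise comparison of $|a|^p$ with $|b|^q$, which has no meaning for operators. We use instead
\[
Q(a,b)=\int_0^\infty\tau\bigl(f(\lambda^{-1/p}a)\,\eta(\lambda^{-1/q}b)^2\bigr)\,d\lambda
\]
with rational functions $f$ and $\eta$, which can be differentiated by the resolvent identity. Noncommutativity produces finitely many terms that the decay of $\|a\|_p$ and $\|b\|_q$ does not control. We make their sum positive by choosing the Taylor coefficients of $f$ to form a positive definite Hankel matrix.

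\paragraph{Beyond GNS detailed balance.}
A KMS-symmetric map does not become trace-symmetric under Haagerup's reduction. We write it as the square of a derivation into a Hilbert space whose inner product is given by the Szeg\H o kernel of a strip. Left multiplication on this space is not a $*$-representation. Pick's theorem nevertheless provides a holomorphic calculus for it, and this is all that $Q$ requires.

\paragraph{Poincar\'e inequalities.}
Let $\Gamma(x,x)=\frac12(L(x^*)x+x^*L(x)-L(x^*x))$ be the gradient form. On a matrix algebra, define
\[
\bar\Gamma(x)=\int_{\mathbb R}\frac{2\,\sigma_t\bigl(\Gamma(\sigma_{-t}x,\sigma_{-t}x)\bigr)}{\cosh2\pi t}\,dt,
\qquad
\|a\|_{\bar\Gamma_p}=\bigl\|h^{1/p}\,\bar\Gamma(ah^{-1/p})\,h^{1/p}\bigr\|_{p/2}^{1/2}.
\]
Under GNS detailed balance $\bar\Gamma(x)=\Gamma(x,x)$, and this is the seminorm of \cite{JW}.

\begin{theorem}\label{poincare}
Let $(T_t)$ be a KMS-detailed-balance QMS on $\mathbb M_d$ with spectral gap $\alpha>0$ on $L^2(\mathbb M_d,\phi)$. Let $E_p$ be the $L^p$ version of the $\phi$-preserving conditional expectation onto its fixed-point algebra. Then for $2\le p<\infty$ and $a=a^*$,
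\[
\|a-E_pa\|_p\le\frac{6p}{\sqrt\alpha}\,\|a\|_{\bar\Gamma_p}.
\]
\end{theorem}

\paragraph{Related work.}
For trace-symmetric QMSs, the angle $\frac\pi2|1-\frac2p|$ follows from the dilation method of \cite{JLX} and the unpublished dilation theorem of \cite{JRS}. Kriegler \cite{Kr} proved that a large class of these semigroups is analytic in the sector corresponding to (i). That is a consequence of (i) and does not give a functional calculus. To our knowledge, (i) was open in the noncommutative case, and no calculus of any angle was known in the generality of (ii) or (iii). The commutative case of (iii) is classical; see \cite{CDMY}. Gao, Junge, Xu and Zhang \cite{GJXZ} gave another proof of the inequality of \cite{JW}, again under GNS detailed balance. We do not treat semigroups that are neither KMS-symmetric nor modular covariant.

\paragraph{Organization of this paper.}
Section~\ref{sec:prelim} constructs the derivation. Section~\ref{sec:bellman} proves the main bilinear estimate. Section~\ref{sec:db} deduces (i) and (ii), and Section~\ref{sec:nonsym} proves (iii). Section~\ref{sec:ex} proves optimality and Theorem~\ref{poincare}. The appendix contains a representation formula for multipliers.

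\paragraph{Notation.}
We write $q=p/(p-1)$, and $\|\cdot\|_p$ for tracial norms. Inner products are linear in the second variable. The constants $c,C>0$ depend only on exponents and angles.

\section{Preliminaries}\label{sec:prelim}

\subsection{From bilinear estimates to multipliers}
The next lemma is a form of the criterion of Cowling, Doust, McIntosh and Yagi \cite{CDMY}. It is proved in the appendix.

\begin{lemma}\label{lem:rep}
Let $0\le\beta<\frac\pi2$ and $\gamma>\frac\pi2-\beta$. For $m\in H_0^\infty(\Sigma_\gamma)$ there is a function $M$ with $\|M\|_\infty\le C\sup_{\Sigma_\gamma}|m|$ such that
\[
m(z)=\sum_\pm\int_0^\infty e^{\pm i\beta}z\exp(-te^{\pm i\beta}z)\,M(t)\,dt,\qquad z\in\Sigma_{\pi/2-\beta}.
\]
\end{lemma}

For self-adjoint $L$, estimate \eqref{eq:calc} therefore holds for all $\gamma>\frac\pi2-\beta$ as soon as
\begin{equation}\label{eq:B}
\int_0^\infty\bigl|\bigl(L\exp(-te^{\pm i\beta}L)x,\,y\bigr)\bigr|\,dt\le C\|x\|_{p,\phi}\|y\|_{q,\phi}.
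\end{equation}

\subsection{A twisted derivation}\label{sec:model}
Until the end of Section~\ref{sec:bellman} we work in the following model, to which Section~\ref{sec:db} reduces the general case. The algebra $\M$ has a faithful normal finite trace $\tau$. We have $\phi=\tau(h\,\cdot)$, not necessarily normalized, where $h$ is positive and invertible with finite spectrum. Finally $L=1-T$, where $T$ is normal, unital, completely positive and KMS-symmetric.

The map $S(x)=h^{1/4}T(h^{-1/4}xh^{-1/4})h^{1/4}$ is $\tau$-symmetric and fixes $h^{1/2}$. For $0<\theta<1$ put $\kappa=\kappa(\theta)=\frac\theta2-\frac14$. The isometry $x\mapsto h^{\theta/2}xh^{\theta/2}$ carries $L$ to the operator
\[
L_\theta x=x-h^\kappa S(h^{-\kappa}xh^{-\kappa})h^\kappa\quad\text{on }L^{1/\theta}(\M,\tau),
\]
and $\tau(L_\theta(x)y)=\tau(xL_{1-\theta}(y))$.

Let $\K$ be the Stinespring bimodule of $S$. It is generated by a vector $v$ with
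\begin{equation}\label{eq:stine}
\la xvy,x'vy'\ra=\tau(y^*S(x^*x')y').
\end{equation}
Since $S$ is symmetric, $j(xvy)=y^*vx^*$ defines an antiunitary involution. Write
\[
v(z)=h^zvh^{-z}=\sum_\nu e^{z\nu}v_\nu ,
\]
where $\nu$ runs over the finitely many differences of eigenvalues of $\log h$. Then $jv_\nu=v_{-\nu}$.

Let $\HH$ be the space of families $\xi=(\xi_\nu)$ in $\K$. Put $\hat\xi(t)=\sum e^{i\nu t}\xi_\nu$ and $g(t)=1/\cosh2\pi t$. For $|\kappa|<\frac14$ define
\[
\la\xi,\xi'\ra_\kappa=\sum_{\nu,\nu'}\frac{e^{\kappa(\nu-\nu')}}{2\cosh\frac{\nu-\nu'}4}\la\xi_\nu,\xi'_{\nu'}\ra
=\int_{\mathbb R}g(t-i\kappa)\la\hat\xi(t),\hat\xi'(t)\ra\,dt .
\]
We give $\HH$ the inner product $\la\cdot,\cdot\ra_0$. The integral formula shows that
\begin{equation}\label{eq:forms}
|\la\xi,\xi'\ra_\kappa|\le\frac{\|\xi\|\,\|\xi'\|}{\cos2\pi\kappa},\qquad
\re\la\xi,\xi\ra_\kappa\ge\cos(2\pi\kappa)\|\xi\|^2 .
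\end{equation}
For $x\in\M$ define $\partial^\theta x\in\HH$ by $(\partial^\theta x)_\nu=e^{\theta\nu/2}v_\nu x-e^{-\theta\nu/2}xv_\nu$. For $\theta=\frac12$, formulas of the following kind appear in \cite{Park,VW,CR}.

\begin{lemma}\label{lem:dir}
If $x=x^*$, then $\tau(L_\theta(x)y)=\la\partial^\theta x,\partial^{1-\theta}y\ra_0$ for all $y\in\M$.
\end{lemma}

\begin{proof}
The function $F(z)=\la v(-\bar z-\kappa),x\,v(z-\kappa)y\ra$ is a finite sum of exponentials, and $\tau(L_\theta(x)y)=\tau(xy)-F(0)$. We have $\widehat{\partial^\theta x}(t)=v(it+\frac\theta2)x-xv(it-\frac\theta2)$. Expanding with \eqref{eq:stine}, the involution $j$ and $S(h^{1/2})=h^{1/2}$, we get
\[
\bigl\la\widehat{\partial^\theta x}(t),\widehat{\partial^{1-\theta}y}(t)\bigr\ra=2\tau(xy)-F(it+\tfrac14)-F(it-\tfrac14).
\]
Now integrate, using $\int g(t)e^{iut}dt=1/(2\cosh\frac u4)$.
\end{proof}

A \emph{field} is a continuous function of $\lambda\in(0,\infty)$ with values in $\M$ or in $\HH$. Fields in $\M$ act on fields in $\HH$ by
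\[
(X\xi Y)_\nu(\lambda)=X(e^\nu\lambda)\,\xi_\nu(\lambda)\,Y(\lambda).
\]
For each $\lambda$ the right action is a $*$-representation, and $\la\xi,\xi'Y\ra_\kappa=\la\xi Y^*,\xi'\ra_\kappa$. Put
\[
\Omega=(e^{\nu/4}v_\nu),\qquad\delta X=\Omega X-X\Omega,\qquad (J\xi)_\nu(\lambda)=-e^{\nu/2}j\xi_{-\nu}(e^\nu\lambda).
\]
Then $\delta$ is a derivation, and direct substitution gives $J\delta X=\delta X^*$ and $J(X\xi Y)=Y^*(J\xi)X^*$. If $h=1$, only $\nu=0$ occurs, and $\delta$ is the usual derivation of \cite{CS}.

\begin{lemma}\label{lem:field}
Let $a=a^*$ and $x(\lambda)=\lambda^{-\theta}a$. Put $\Lambda(\xi)=\int_0^\infty\la\delta x,\xi\ra_{\kappa(\theta)}\,d\lambda$. If the fields $Y$ and $\xi$ are integrable against $\lambda^{-\theta}d\lambda$, then
\[
\Lambda(\delta Y)=\int_0^\infty\tau(L_\theta(x)Y)\,d\lambda,\qquad\Lambda(J\xi)=\overline{\Lambda(\xi)}.
\]
\end{lemma}

\begin{proof}
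We have $\Lambda(\xi)=\la\partial^\theta a,\Xi\ra_0$, where $\Xi_\nu=e^{-\kappa\nu}\int\lambda^{-\theta}\xi_\nu\,d\lambda$. For $\xi=\delta Y$, a change of variable gives $\Xi=\partial^{1-\theta}\int\lambda^{-\theta}Y\,d\lambda$, and Lemma~\ref{lem:dir} applies. The same change of variable shows that replacing $\xi$ by $J\xi$ replaces $\Xi$ by $(-j\Xi_{-\nu})_\nu$. This map is antiunitary on $\HH$ and fixes $\partial^\theta a$.
\end{proof}

We call the second identity \emph{reflection}.

\subsection{A consequence of Pick's theorem}

\begin{lemma}\label{lem:pick}
Let $U,V$ be holomorphic on the strip $|\im\nu|<\pi$, and let $W$ be holomorphic there with values in a Hilbert space. If $\|W\|^2\le\re(\bar UV)$ on the strip, then the kernel
\[
\frac{\frac12\bigl(\overline{U(\nu)}V(\nu')+\overline{V(\nu)}U(\nu')\bigr)-\la W(\nu),W(\nu')\ra}{2\cosh\frac{\nu-\nu'}4},\qquad\nu,\nu'\in\mathbb R,
\]
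is positive semidefinite.
\end{lemma}

\begin{proof}
We may assume $U+V\not\equiv0$. The function $\Phi=(2W,U-V)/(U+V)$ takes values in a Hilbert unit ball, so its singularities are removable. The map $\nu\mapsto e^{\nu/2}$ sends the strip onto the right half-plane. By Pick's theorem, the kernel $(1-\la\Phi(\nu),\Phi(\nu')\ra)/(e^{\nu/2}+e^{\nu'/2})$ is positive semidefinite. Conjugate it by $\frac12e^{\nu/4}(U+V)$.
\end{proof}

We apply this lemma to functions that also depend on left and right multiplication by a self-adjoint element. These two operators commute on $\K$, so it suffices to check the hypothesis on their joint spectrum.

\section{The bilinear estimate for symmetric QMSs}\label{sec:bellman}

Fix $2<p<\infty$ and put $\beta_p=\arcsin(1-\frac2p)$. We treat two cases together.
\begin{enumerate}
\item[(T)] $h=1$; $Z$ is a self-adjoint unitary with $Zv=vZ$; $a_0,b_0$ are self-adjoint and anticommute with $Z$; and $\omega=e^{i\beta Z}$ with $|\beta|<\frac\pi2-\beta_p$.
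\item[(K)] $a_0,b_0$ are positive and invertible; $Z=0$ and $\omega=1$.
\end{enumerate}
Case (T) encodes complex time. Let $a=a_t$ and $b=b_t$ solve
\[
\dot a=-L_{1/p}(\omega a),\qquad\dot b=-L_{1/q}(\omega^*b).
\]
This flow preserves the conditions in (T) and (K).

\begin{proposition}\label{prop:bil}
In both cases,
\[
\int_0^\infty\max_{\psi\in\mathbb R}\bigl|\tau\bigl(L_{1/p}(e^{i\psi Z}a_t)\,b_t\bigr)\bigr|\,dt\le C\bigl(\|a_0\|_p^p+\|b_0\|_q^q\bigr).
\]
\end{proposition}

\subsection{Auxiliary lemmas}
Fix an integer $N\ge p/2$ and a number $s$ with $1-\frac q2<s<\frac12$. Define
\begin{gather*}
x=\lambda^{-1/p}a,\qquad w=\lambda^{-1/q}b,\qquad\chi(z)=\Bigl(\frac z{z-i}\Bigr)^N,\qquad\varrho(w)=1+|w|^s,\\
\fa(\xi,\xi')=\la\omega\xi,\xi'\ra_{\kappa(1/p)},\qquad\fb(\xi,\xi')=\la\omega^*\xi,\xi'\ra_{\kappa(1/q)}.
\end{gather*}
In (K), $\varrho$ is the holomorphic function $1+z^s$. By \eqref{eq:forms}, both forms are bounded and $\re\fa(\xi,\xi)\ge c\|\xi\|^2$.

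\begin{lemma}\label{lem:left}
\begin{enumerate}
\item[(a)] In (T), left multiplication by $\varphi(x)$ or $\varphi(w)$ has norm at most $\sup_{\mathbb R}|\varphi|$. In (K), for holomorphic $\varphi$, the respective bounds are $\sup_{\Sigma_{\pi/p}}|\varphi|$ and $\sup_{\Sigma_{\pi/q}}|\varphi|$.
\item[(b)] If $R=(ik-x)^{-1}$ with $1\le|k|\le N$, and $0<\varepsilon<1$, then
$\|xR\,\xi\|\le C\varepsilon\|\xi\|+C\varepsilon^{-N}\|\chi(x)\xi\|$.
\item[(c)] $|\fb(\xi,\xi')|\le C\|\varrho(w)^{-1}\xi\|\,\|\varrho(w)\xi'\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear in (T). In (K) it is Lemma~\ref{lem:pick} with $U=V$ constant, since $x(e^\nu\lambda)=e^{-\nu/p}x(\lambda)$ and $w(e^\nu\lambda)=e^{-\nu/q}w(\lambda)$.

For (b), split $1=(1-\chi(x/\varepsilon))+\chi(x/\varepsilon)$ and use (a). On $\mathbb R$ and on $\Sigma_{\pi/p}$ we have $|z(1-\chi(z/\varepsilon))|\le C\varepsilon$ and $|\chi(z/\varepsilon)/\chi(z)|\le C\varepsilon^{-N}$.

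In (T), part (c) holds because $\omega$ commutes with $|w|$. In (K), write $\xi=\varrho(w)\xi_0$ and $\kappa=\kappa(1/q)$. The definition of the forms gives
\[
\la\xi,\xi'\ra_\kappa=\la\xi_0,\xi'\ra_\kappa+\la\xi_0,w^s\xi'\ra_{\kappa-s/q}.
\]
Since $s<\frac12$, we have $|\kappa-s/q|<\frac14$. Now apply \eqref{eq:forms} and (a).
\end{proof}

All error terms below will be bounded by
\[
D(\lambda)=\|\delta x\,\chi(x)\|^2+\|\chi(x)\,\delta x\|^2+\|\varrho(w)^{-1}\,\delta w\,(1+|w|)^{-1}\|^2.
\]

\begin{lemma}\label{lem:diss}
$\displaystyle\int_0^\infty D\,d\lambda\le-C\frac d{dt}\bigl(\|a\|_p^p+\|b\|_q^q\bigr)$.
\end{lemma}

The proof in (T) is an operator form of the inequality of Liskevich and Perelmuter \cite{LP}; compare \cite{Kr}. The proof in (K) contains an $L^p$-regularity estimate of the kind studied in \cite{Wang}.

\begin{proof}
Let $l$ and $r$ denote left and right multiplication by $a$ on $\K$, and put $l_\nu=e^{-\nu/p}l$. The vectors in the first two terms of $D$ have components $e^{\nu/4}\mu(\lambda^{-1/p}l_\nu,\lambda^{-1/p}r)v_\nu$, where $|\mu(l,r)|\le C|r-l|\min(1,|l|+|r|)^N$. Since $2<p<2N+2$,
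\begin{equation}\label{eq:symbol}
\int_0^\infty|\mu(\lambda^{-1/p}l,\lambda^{-1/p}r)|^2d\lambda\le C|r-l|^2(|l|+|r|)^{p-2}.
\end{equation}
Here $l,r$ are real in (T), while $l\in\Sigma_{\pi/p}$ and $r>0$ in (K). The third term has the same form with $(b,q)$ in place of $(a,p)$, and with $|\mu(l,r)|\le C|r-l|(1+|l|+|r|)^{-s}$. Since $2-2s<q<2$, it satisfies \eqref{eq:symbol} with $q$ in place of $p$. The rest of the proof is the same for both exponents, so we give it for $a$. Put $\rho=|1-\frac2p|=\sin\beta_p$.

\emph{Case (T).} Write $l'=\operatorname{sgn}(l)|l|^{p-1}$, and likewise $r'$. Left multiplication by $Z$ anticommutes with $l$ and commutes with $r$. Lemma~\ref{lem:dir} gives
\[
-\frac1p\frac d{dt}\|a\|_p^p=\tfrac12\re\la v,(r-l)\omega^*(r'-l')v\ra=\tfrac12\la v,(X\cos\beta+Y\sin\beta)v\ra,
\]
where
\[
X=(r-l)(r'-l')=X_0-X_1,\quad X_0=|l|^p+|r|^p,\quad X_1=lr'+rl',\quad Y=-iZ(lr'-rl').
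\]
The self-adjoint operators $X_1$ and $Y$ anticommute with each other and commute with $X_0$. Also $X_1^2=Y^2+4|lr|^p$. The inequality $\sinh\rho u\le\rho\sinh u$ for $u\ge0$ gives $Y^2\le\rho^2(|l|^p-|r|^p)^2$. Hence
\[
(X_1\pm Y\cot\beta_p)^2=\rho^{-2}Y^2+4|lr|^p\le X_0^2,
\]
so that $\pm Y\le X\tan\beta_p$. Our choice of $\beta$ now gives
$X\cos\beta+Y\sin\beta\ge cX\ge c'|r-l|^2(|l|+|r|)^{p-2}$. Together with \eqref{eq:symbol}, this proves the claim.

\emph{Case (K).} Put $u=\frac12(\nu+p\log(r/l))$. Lemma~\ref{lem:dir} gives
\[
-\frac1p\frac d{dt}\|a\|_p^p=\re\bigl\la(U(\nu)v_\nu),(V(\nu)v_\nu)\bigr\ra_0,\quad
U=2(lr)^{\frac12}\sinh\frac up,\quad V=2(lr)^{\frac{p-1}2}\sinh\frac uq .
\]
On the strip we have $u=u_1+iu_2$ with $|u_2|<\frac\pi2$. Let $c_0=\cos\frac{\pi\rho}2$. Convexity, and monotonicity in $|u_2|$, give
\[
\cosh\rho u_1-1\le\rho^2(\cosh u_1-1),\qquad\cos\rho u_2-\rho^2\cos u_2\ge c_0,\qquad\frac{1-\cos\rho u_2}{1-\cos u_2}\le1-c_0 .
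\]
Therefore
\begin{align*}
\re(\bar UV)&=2(lr)^{p/2}(\cosh u_1\cos\rho u_2-\cosh\rho u_1\cos u_2)\\
&\ge2c_0(lr)^{p/2}(\cosh u_1-\cos u_2)=c_0\bigl|e^{\nu/4}(r^{p/2}-l_\nu^{p/2})\bigr|^2 .
\end{align*}
Since $|\arg l_\nu|\le\pi/p$, we also have $|r^{p/2}-l_\nu^{p/2}|^2\ge c|r-l_\nu|^2(r+|l_\nu|)^{p-2}$. By \eqref{eq:symbol}, Lemma~\ref{lem:pick} applies to the $L^2(d\lambda)$-valued function $W(\nu)=c\,e^{\nu/4}\mu(\lambda^{-1/p}l_\nu,\lambda^{-1/p}r)$. This proves the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bil}}
Let $z_k=ik$ for $1\le|k|\le N$. By solving a Vandermonde system and symmetrizing, choose $c_k$ with $c_{-k}=\bar c_k$ and
\begin{equation}\label{eq:hankel}
\sum_kc_kz_k^{-n-3}=\frac1{n+1},\qquad0\le n\le2N-2 .
\end{equation}
Let $\eta(z)=z/(1+z^2)$ in (T) and $\eta(z)=z/(1+z)$ in (K). Put
\[
R_k=(z_k-x)^{-1},\qquad F=\sum_kc_kR_k,\qquad y=\eta(w),\qquad Q=\int_0^\infty\tau(Fy^2)\,d\lambda .
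\]
The fields $F$ and $y$ are self-adjoint and bounded by $C$. Since $q<2$,
\begin{equation}\label{eq:Qbound}
|Q|\le C\int_0^\infty\tau(y^2)\,d\lambda=C\|b\|_q^q .
\end{equation}
The field $y$ is a constant plus a linear combination of resolvents $P=(\zeta-w)^{-1}$, where $\zeta=\pm i$ in (T) and $\zeta=-1$ in (K). We have $\delta R_k=R_k\,\delta x\,R_k$ and $\delta P=P\,\delta w\,P$. By Lemma~\ref{lem:left}(a), left multiplication by $R_k$, $P$ and $\varrho(w)^2P$ is bounded. In particular,
\begin{equation}\label{eq:dy}
\|\delta y\|+\|\varrho(w)^{-1}\delta w\,P\|+\|\varrho(w)\,\delta P\|\le C\sqrt D .
\end{equation}
The integrands below are $O(\lambda^{-1/q})$ at $0$ and $O(\lambda^{-2/q})$ at $\infty$, locally uniformly in $t$. So we may differentiate under the integral and apply Lemma~\ref{lem:field}. Write
\[
-\dot Q=\mathrm I+\mathrm{II},\qquad\mathrm I=-\int\tau(\dot Fy^2)\,d\lambda,\qquad\mathrm{II}=-2\re\int\tau(\dot yFy)\,d\lambda .
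\]

\emph{Step 1: expansion of the resolvents.}
For $0\le n<N$ put $e_n=x^n(1+x^{2N})^{-1}$ and $u_n=\delta x\,e_ny$, and let $|u|^2=\sum\|u_n\|^2$. As functions of a real variable, $1-e_0$ and $R_k-\sum_nz_k^{-n-1}e_n$ are bounded by $C|\chi|$. Hence
\begin{equation}\label{eq:expand}
\Bigl\|\delta x\,R_ky-\sum_nz_k^{-n-1}u_n\Bigr\|\le C\sqrt D,\qquad
\|\delta x\,y\|+\|\delta(Fy)\|\le C(|u|+\sqrt D).
\end{equation}
Also $R_k=z_k^{-1}(1+xR_k)$ and $\|\chi(x)u_n\|\le\sqrt D$. So Lemma~\ref{lem:left}(b) gives
\begin{equation}\label{eq:middle}
\|R_ku_n-z_k^{-1}u_n\|\le C\varepsilon|u|+C\varepsilon^{-N}\sqrt D .
\end{equation}

\emph{Step 2: the term $\mathrm I$.}
Since $\dot R_k=R_k\dot xR_k$, Lemma~\ref{lem:field} applied to the self-adjoint element $\omega a$ gives
\[
\mathrm I=\sum_kc_k\int\fa\bigl(\delta x,\;\delta(R_ky)\,yR_k+R_ky\,\delta(yR_k)\bigr)\,d\lambda .
\]
By reflection, with $k$ replaced by $-k$, the two parts of this sum are complex conjugates. Thus
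\[
\mathrm I=2\re\sum_kc_k\int\fa\bigl(\delta x\,R_k^*y,\;R_k(\delta x\,R_ky+\delta y)\bigr)\,d\lambda .
\]
Insert \eqref{eq:dy}, \eqref{eq:expand} and \eqref{eq:middle}, and use \eqref{eq:hankel}. Up to an error of at most $C\varepsilon|u|^2+C_\varepsilon\sqrt D(|u|+\sqrt D)$, the sum of the integrands equals
\[
\sum_{n,n'}\frac{\fa(u_n,u_{n'})}{n+n'+1}=\int_0^1\fa\Bigl(\sum_n\sigma^nu_n,\sum_n\sigma^nu_n\Bigr)d\sigma .
\]
Its real part is at least $c|u|^2$, because $\fa$ is coercive and the $N\times N$ Hilbert matrix is positive definite. Taking $\varepsilon$ small, we obtain
\[
\mathrm I\ge\int(c|u|^2-CD)\,d\lambda .
\]

\emph{Step 3: the term $\mathrm{II}$.}
By Lemma~\ref{lem:field}, $\mathrm{II}$ is the real part of a fixed linear combination of the integrals
\[
\int\fb\bigl(\delta w,\;\delta P\,FyP+P\,\delta(Fy)P+PFy\,\delta P\bigr)\,d\lambda .
\]
In the first two terms, move the last factor $P$ to the first argument. Lemma~\ref{lem:left}(c), \eqref{eq:dy} and \eqref{eq:expand} then bound them by $CD$ and $C\sqrt D(|u|+\sqrt D)$, respectively. Reflection replaces the third term by $\delta P^*\,yFP^*$, which is estimated like the first. Hence
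\[
|\mathrm{II}|\le C\int\sqrt D(|u|+\sqrt D)\,d\lambda .
\]

\emph{Step 4: conclusion.}
By Steps 2 and 3 and Lemma~\ref{lem:diss}, for $C_1$ large enough,
\begin{equation}\label{eq:mono}
-\frac d{dt}\bigl(Q+C_1\|a\|_p^p+C_1\|b\|_q^q\bigr)\ge c\int(|u|^2+D)\,d\lambda .
\end{equation}
By scaling, $b=c\int\lambda^{-1/p}y^3\,d\lambda$; in (T) this uses that $\eta$ is odd. Lemma~\ref{lem:field} gives
\[
\tau\bigl(L_{1/p}(e^{i\psi Z}a)b\bigr)=c\int\bigl\la e^{i\psi Z}\delta x,\;\delta y\,y^2+y\,\delta y\,y+y^2\delta y\bigr\ra_{\kappa(1/p)}\,d\lambda .
\]
After reflecting the last term, we can bound this by $C\int\|\delta x\,y\|\,\|\delta y\|\,d\lambda\le C\int(|u|^2+D)\,d\lambda$. Now integrate \eqref{eq:mono} in $t$ and use \eqref{eq:Qbound} together with $\|b_t\|_q\le\|b_0\|_q$. \qed

\section{Functional calculus under detailed balance}\label{sec:db}

The case $p=2$ is the spectral theorem, so by duality we may assume $p>2$.

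\subsection{Proof of (i) and (ii) in the model}
For (i), suppose $h=1$, and let $x,y\in\M$. Apply case (T) to $\mathrm{Id}\otimes T$ on $\mathbb M_2(\M)$ with
\[
Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad a_0=\begin{pmatrix}0&x\\x^*&0\end{pmatrix},\qquad b_0=\begin{pmatrix}0&y^*\\y&0\end{pmatrix}.
\]
Both $x$ and $y$ evolve by $\exp(-te^{i\beta}L)$, so the integrand in Proposition~\ref{prop:bil} is $2|\tau(L\exp(-2te^{i\beta}L)x\cdot y)|$. By homogeneity, \eqref{eq:B} holds for every $\beta<\frac\pi2-\beta_p$. This proves (i) when $h=1$.

For (ii), case (K) and a decomposition into positive parts give \eqref{eq:B} with $\beta=0$ for every exponent $p_0>2$. We now interpolate as in \cite{Stein,Cow}. Fix $\beta<\frac\pi2$ and a function $M$ with $|M|\le1$ and compact support in $(0,\infty)$. Put
\[
U_\zeta=\int_0^\infty M(t)\,e^{\pm i\beta\zeta}L\exp(-te^{\pm i\beta\zeta}L)\,dt,\qquad0\le\re\zeta\le1 .
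\]
On $\re\zeta=0$ these operators are uniformly bounded on $L^{p_0}(\M,\phi)$. On the whole strip they are bounded by $1/\cos\beta$ on $L^2(\M,\phi)$. Kosaki's spaces form a complex interpolation scale \cite{Kos}. Stein's interpolation theorem therefore gives \eqref{eq:B} on $L^p$ with angle $\beta\vartheta$, where $\frac1p=\frac{1-\vartheta}{p_0}+\frac\vartheta2$. As $p_0\to\infty$ and $\beta\to\frac\pi2$, this angle tends to $\pi/p$. Hence the calculus has angle $\frac\pi2-\frac\pi p$.

\subsection{Haagerup's reduction}\label{sec:red}
All constants so far are uniform, so it remains to approximate. If contractions $T_n$ on $L^2$ converge strongly to $T$, then $m(1-T_n)\to m(1-T)$ strongly. This follows from the continuous functional calculus in the self-adjoint case, and from the Cauchy integral when $\gamma>\frac\pi2$. In the same way $m((1-T_\varepsilon)/\varepsilon)\to m(L)$ strongly as $\varepsilon\to0$. Since \eqref{eq:calc} is invariant under rescaling of $L$, we may assume $L=1-T$.

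We use the following form of \cite[Theorems 2.1 and 4.1]{HJX}; see also \cite[Section 4.5]{JW}. There is an extension $(\widehat\M,\widehat\phi)$ of $(\M,\phi)$ with an increasing sequence of subalgebras $\M_k$ whose union is weak$^*$-dense. There are $\widehat\phi$-preserving conditional expectations $\mathbb E$ onto $\M$ and $\mathbb E_k$ onto $\M_k$. Each $\M_k$ has a faithful normal finite trace $\tau_k$, for which $\widehat\phi$ has a bounded invertible density $d_k$. If $T$ commutes with $\sigma_t$, it extends to a $\widehat\phi$-preserving normal unital completely positive map $\widehat T$. This map preserves $\M_k$, is a bimodule map over the algebra generated by $d_k$, and inherits GNS symmetry.

In cases (i) and (iii), $\widehat T|_{\M_k}$ is therefore $\tau_k$-symmetric or $\tau_k$-preserving, respectively. It also commutes with the isometry $x\mapsto d_k^{1/2p}xd_k^{1/2p}$. The tracial result thus gives \eqref{eq:calc} on each $\M_k$, hence on $\widehat\M$ by density, and hence on $\M$.

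In case (ii), the maps $\mathbb E_kT\mathbb E\,\mathbb E_k$ are KMS-symmetric, take values in $\M_k$, and converge strongly to $T\mathbb E$ on $L^2(\widehat\M,\widehat\phi)$. So we may assume that $\M$ has a finite trace and that $h$ is bounded and invertible. Choose $k$ with finite spectrum and $(1-\varepsilon)h^{1/2}\le k\le h^{1/2}$. Then $e=k-(1-\varepsilon)S(k)$ is positive and has norm $O(\varepsilon)$. Put
\[
f=k^{-1/2}(k^{1/2}ek^{1/2})^{1/2}k^{-1/2},\qquad S_\varepsilon(x)=(1-\varepsilon)S(x)+fxf .
\]
The map $S_\varepsilon$ is completely positive and $\tau$-symmetric, and it fixes $k$. So $(k^2,S_\varepsilon)$ is an instance of the model, and it converges in norm to $(h,S)$ as $\varepsilon\to0$. This completes the proof of (i) and (ii).

\section{Functional calculus without symmetry}\label{sec:nonsym}

We prove (iii). By Section~\ref{sec:red}, we may assume that $L=1-T$, where $T$ preserves a finite trace $\tau$. The trace adjoint $T^*$ is in the same class, so by duality and interpolation we may assume $p>2$.

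Given $\gamma>\frac\pi2$, choose $\mu<1$ with $\mu\gamma>\frac\pi2$. By the binomial series, $1-L^\mu$ is a convex combination of powers of $T$. By the unitary dilation of $T$ on $L^2$, the numerical range of $L^\mu$ lies in $\overline{\Sigma}_{\mu\pi/2}$. The same dilation lets us substitute $L^\mu$ into Lemma~\ref{lem:rep}, with $\beta=0$ and the function $m(z^{1/\mu})$. Renaming $L^\mu$ as $L$, it suffices to prove \eqref{eq:B} with $\beta=0$ under the sector condition
\begin{equation}\label{eq:sector}
|\tau(L(X)Y)|\le C\,\E(X)^{1/2}\E(Y)^{1/2},\qquad\E(X)=\re\tau(X^*LX)=\E(X^*).
\end{equation}

Define $\K$ by \eqref{eq:stine} with $S=T$, and put $\delta X=vX-Xv$. Then
\begin{equation}\label{eq:gamma}
\la\delta X,\delta Y\,W\ra=\tau\bigl([L(X^*)Y+X^*L(Y)-L(X^*Y)]W\bigr),\qquad\|\delta X\|^2=2\E(X).
\end{equation}
Let $\delta_*$ be the corresponding derivation for $T^*$, so that $\|\delta_*X\|=\|\delta X\|$. Let $a,b$ be positive invertible solutions of $\dot a=-La$ and $\dot b=-L^*b$. With $x,w,N$ as before, put
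\[
R_k=(k+x)^{-1}\quad(1\le k\le N),\qquad P=(1+w)^{-1},\qquad y=1-P .
\]
Choose real $c_k$ such that $x^\sharp=x-c_0-\sum c_kR_k$, as a function of $x$, is $O(x^{N+1})$ at $0$. Set
\[
D=\|\delta x^\sharp\|^2+\|P^{1/2}\delta_*w\,P\|^2,\qquad u_k=\|R_k^{1/2}\delta x\,R_ky\| .
\]
Then $\|\delta y\|\le\sqrt D$ and $\|\delta R_k\,y\|\le u_k$. With $l,r$ as in Lemma~\ref{lem:diss},
\[
-\frac1p\frac d{dt}\|a\|_p^p=\Bigl\la v,\Bigl(\frac{l^p}p+\frac{r^p}q-lr^{p-1}\Bigr)v\Bigr\ra\ge c\la v,(r-l)^2(l+r)^{p-2}v\ra,
\]
and similarly for $b$. The symbols in $D$ satisfy \eqref{eq:symbol}, so the conclusion of Lemma~\ref{lem:diss} holds.

Write $R=R_k$. Identity \eqref{eq:gamma} with $(X,Y,W)=(R,y,y)$, together with \eqref{eq:sector}, gives
\begin{equation}\label{eq:cross}
|\tau(L(R)y^2)|=\bigl|\la\delta R,\delta y\,y\ra+\tau(L(Ry)y)-\tau(L(y)yR)\bigr|\le C\sqrt D(u_k+\sqrt D).
\end{equation}
Since $\dot R=RL(x)R$, the same identity with $(X,Y,W)=(k+x,R,y^2R)$ gives
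\[
-\tau(\dot Ry^2)=u_k^2+\tau(L(R)y^2).
\]
In the same way, for $G=Ry+yR$,
\[
|\tau(\dot yG)|=\bigl|\tau(L^*(P)G)+\la\delta_*w\,P,\;P\,\delta_*w\,PG\ra\bigr|\le C\sqrt D(u_k+\sqrt D).
\]
Thus $Q=\sum_k\int\tau(R_ky^2)\,d\lambda$ satisfies \eqref{eq:Qbound} and \eqref{eq:mono}, with $|u|^2=\sum u_k^2$. Finally, $b=c\int\lambda^{-1/p}y^2d\lambda$. Using \eqref{eq:sector} for $x^\sharp$ and \eqref{eq:cross} for the $R_k$, we get
\[
|\tau(L(a)b)|=c\Bigl|\int\tau\Bigl(L\Bigl(x^\sharp+\sum_kc_kR_k\Bigr)y^2\Bigr)d\lambda\Bigr|\le C\int(|u|^2+D)\,d\lambda .
\]
Integration in $t$ proves \eqref{eq:B} with $\beta=0$, and hence (iii).

\section{Examples and Applications}\label{sec:ex}

\subsection{Optimality of the angles}
The angle in (i) is optimal for the classical Ornstein--Uhlenbeck semigroup \cite{GMMST}. For the other two cases, note that \eqref{eq:calc} excludes nonzero approximate eigenvalues $\zeta\notin\overline\Sigma_\gamma$: take $m(z)=z/((z-\zeta)(z+1))$. Rotation of the circle has purely imaginary eigenvalues, so (iii) is optimal.

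For (ii), fix $n$. On $\mathbb C^{n^2}$ consider the matrices
\[
A_{jj'}=\frac1{2n\cosh\frac{j-j'}{2n}},\qquad k=\varepsilon\operatorname{diag}(e^{j/n}),\qquad B=Ak+kA=\Bigl(\tfrac1n\sqrt{k_jk_{j'}}\Bigr)\ge0 .
\]
Choose $\varepsilon$ so that $g_0=\frac12\operatorname{Tr}(Bk)\le\frac1n$. On $\mathbb Ce_0\oplus\mathbb C^{n^2}$ put $h^{1/2}=1\oplus k$, $G=g_0\oplus A$ and
\[
L_{1/2}(X)=GX+XG-X_{00}B-\operatorname{Tr}(BX)\,e_0e_0^* .
\]
This operator is self-adjoint, annihilates $h^{1/2}$, and generates a completely positive semigroup. It therefore defines a KMS-detailed-balance QMS.

Let $\sigma=\frac12-\frac1p$. On the columns $\xi e_0^*$ with $\xi\in\mathbb C^{n^2}$, the Schatten norm is Euclidean and $L_{1/p}$ acts as $k^{-\sigma}Ak^\sigma+g_0$. Test this matrix on $\xi_j=e^{itj/n}$. The entries of the image are uniformly bounded. For all but $o(n^2)$ indices $j$, the $j$th entry divided by $\xi_j$ is a Riemann sum that converges to
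\[
\int_{\mathbb R}\frac{e^{(\sigma+it)u}}{2\cosh(u/2)}\,du=\frac\pi{\cos\pi(\sigma+it)} .
\]
So this number is an approximate eigenvalue on $L^p$ for the direct sum of these QMSs over $n$. As $|t|\to\infty$, its argument tends to $\pm\pi\sigma$. This single QMS shows that (ii) is optimal for every $p$, which completes the proof of Theorem~\ref{main}.

\subsection{Unconditional decomposition in time}
\begin{corollary}
Let $(T_t)$ satisfy KMS detailed balance and let $1<p<\infty$. For all $0<t_0<\dots<t_n$ and $|\epsilon_k|\le1$,
\[
\Bigl\|\sum_{k<n}\epsilon_k(T_{t_k}-T_{t_{k+1}})x\Bigr\|_{p,\phi}\le C_p\|x\|_{p,\phi}.
\]
\end{corollary}
\begin{proof}
The multiplier is bounded by $1/\cos\gamma$ on $\Sigma_\gamma$ for every $\gamma<\frac\pi2$.
\end{proof}
For the Gibbs samplers of \cite{CKG}, the constant is independent of the Hamiltonian, the temperature and the system size.

\subsection{Proof of the Poincar\'e inequality}
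We prove Theorem~\ref{poincare}. Approximating $L$ by $(1-T_\varepsilon)/\varepsilon$ and rescaling, we may assume $L=1-T$, so Section~\ref{sec:model} applies. Let $\N$ be the fixed-point algebra. It is invariant under $\sigma_t$, and the seminorm vanishes on $L^p(\N)$. We may therefore assume $E_pa=0$.

Let $x=\lambda^{-1/p}a$, and evaluate all fields at $\lambda=1$. We have $\widehat{\delta x}(t)=[v(\frac14+it),ah^{-1/p}]\,h^{1/p}$. Hence \eqref{eq:stine} gives, for $W\in\mathbb M_d$,
\begin{equation}\label{eq:gbar}
\|\delta x\,W\|^2=\operatorname{Tr}\bigl(W^*h^{1/p}\bar\Gamma(ah^{-1/p})h^{1/p}W\bigr).
\end{equation}
Put $\mu=\frac p2-1$ and $f_\pm=a_\pm^{p/2}$. For real $l,r$ and $|\im\nu|<\pi$,
\[
\bigl|r_\pm^{p/2}-e^{-\nu/2}l_\pm^{p/2}\bigr|\le\frac p2\,\bigl|r-e^{-\nu/p}l\bigr|\;\bigl||r|^\mu+e^{-\mu\nu/p}|l|^\mu\bigr| .
\]
To see this, note that $e^{-\nu/p}$ and $e^{-\mu\nu/p}$ have positive real parts. The last factor therefore dominates the modulus of each of its summands. If $lr\le0$, the same holds for the middle factor. If $lr>0$, integrate the derivative of $z^{p/2}$ along a segment.

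Lemma~\ref{lem:pick} now gives
\[
\|\partial^{1/2}f_\pm\|\le\frac p2\bigl\|\delta x\,|x|^\mu+|x|^\mu\delta x\bigr\| .
\]
The two fields on the right are exchanged by $J$, which is isometric on fields proportional to $\lambda^{-1/2}$. By the spectral gap, Lemma~\ref{lem:dir}, \eqref{eq:gbar} and H\"older's inequality,
\[
\sqrt\alpha\,\|f_\pm-E_2f_\pm\|_2\le p\,\bigl\|\delta x\,|x|^\mu\bigr\|\le p\,\|a\|_{\bar\Gamma_p}\|a\|_p^\mu .
\]
Ricard's estimate for the Mazur map \cite[Lemma 2.2]{Ric} states that, for positive $f$ and $f'$,
\[
\|f^{2/q}-f'^{\,2/q}\|_q\le3\|f-f'\|_2\max(\|f\|_2,\|f'\|_2)^{2/q-1}.
\]
The elements $(E_2f_\pm)^{2/q}$ lie in $L^q(\N)$, so they pair to zero with $a$. Therefore
\[
\|a\|_p^p=\sum_\pm\pm\operatorname{Tr}\Bigl(a\bigl(f_\pm^{2/q}-(E_2f_\pm)^{2/q}\bigr)\Bigr)\le\frac{6p}{\sqrt\alpha}\,\|a\|_{\bar\Gamma_p}\|a\|_p^{1+2\mu}.
\]
Since $1+2\mu=p-1$, the theorem follows. \qed

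\appendix
\section{Proof of Lemma~\ref{lem:rep}}
Let $\Psi(u)=\sum_\pm e^{u\pm i\beta}\exp(-e^{u\pm i\beta})$. Its Fourier transform is $\widehat\Psi(s)=2\cosh(\beta s)\,\Gamma(1-is)$, where $\Gamma$ now denotes Euler's function. Choose $\gamma'$ with $\frac\pi2-\beta<\gamma'<\gamma$, and put $f(u)=m(e^{u+i\gamma'})+m(e^{u-i\gamma'})$. The Poisson formula for a strip gives $m(e^u)=(P*f)(u)$, where $\widehat P(s)=1/(2\cosh\gamma's)$.

By Stirling's formula, $\widehat P/\widehat\Psi$ is holomorphic and exponentially decaying in a strip around $\mathbb R$. It is therefore the Fourier transform of some $k\in L^1(\mathbb R)$. Then $m(e^u)=(\Psi*k*f)(u)$. This is the claimed formula for $z>0$, with $M(e^{-u})=(k*f)(u)$. It extends to $\Sigma_{\pi/2-\beta}$ by analytic continuation. \qed

\end{document}
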